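\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\A{\mathcal A}\def\V{\mathcal V}
\def\FF{\mathbb F}\def\QQ{\mathbb Q}
\def\bG{\mathbf G}\def\bM{\mathbf M}\def\bC{\mathbf C}\def\bS{\mathbf S}
\def\HH{\widetilde H}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Cos}{Cos}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSU}{PSU}\DeclareMathOperator{\PGU}{PGU}

\title{Quillen's conjecture and blocks of finite groups}
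\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Quillen's conjecture holds block by block at odd primes: if $p$ is odd and $O_p(G)=1$, then the poset of non-trivial Brauer pairs of every $p$-block of the finite group $G$ has non-zero reduced homology. The case of the principal block is the original conjecture. The main tool is that, in a group of Lie type in odd characteristic different from $p$, the conjugates of an \emph{arbitrary} elementary abelian $p$-subgroup of rank $r$ support an $(r-1)$-cycle. For $p=2$ we obtain the result for blocks of maximal defect.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and $p$ a prime. The topology of the poset of non-trivial $p$-subgroups of $G$ was first studied by Brown \cite{Brown}. Quillen \cite{Quillen} showed that this poset is homotopy equivalent to its subposet $\A_p(G)$ of elementary abelian subgroups, and that it is contractible when $O_p(G)\neq1$. He predicted the converse:
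\[
\text{if $O_p(G)=1$, then $\A_p(G)$ is not contractible.}
\]
Quillen settled the solvable case, Alperin the $p$-solvable case \cite[Theorem 8.2.12]{Smith}, and Aschbacher and Kleidman the almost simple case \cite{AK}. Aschbacher and Smith \cite{AS} reduced the case $p>5$ to a statement on unitary groups, and Piterman and Smith \cite{PS} extended the reduction to all odd primes. That statement is the subject of the paper of D\'iaz Ramos \cite{DR} which prompted this work; see Remark \ref{rmk:DR}. After further reductions for $p=2$ \cite{Pit}, a recent preprint \cite{OAI} states that $\HH_*(\A_p(G);\QQ)\neq0$ whenever $O_p(G)=1$, for every prime.

The poset $\A_p(G)$ is one member of a family indexed by the $p$-blocks of $G$. For a block $b$, let $\A_p(b)$ be the poset of $b$-Brauer pairs $(A,e)$, in the sense of Alperin and Brou\'e \cite{AB}, with $A$ non-trivial and elementary abelian. It is homotopy equivalent to the poset of all non-trivial $b$-Brauer pairs, and it has been studied by Glesser and Linckelmann \cite{GL} and by Rossi \cite{Rossi}. By Brauer's third main theorem, $\A_p(b)=\A_p(G)$ when $b$ is the principal block. Our main result is that, for $p$ odd, Quillen's conjecture holds for the whole family.

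\begin{introtheorem}\label{A}
Let $p$ be an odd prime, $G$ a finite group with $O_p(G)=1$, and $b$ any $p$-block of $G$. Then $\HH_*(\A_p(b);\FF_2)\neq0$, and hence $\A_p(b)$ is not contractible. Moreover, $\HH_*(\A_p(b);\QQ)\neq0$, except possibly when $p=3$ and $G$ has a component of type $A_7$ or $M_{11}$.
\end{introtheorem}

Here the type of a component $L$ is $L/Z(L)$, and the empty poset has non-zero homology in degree $-1$. Most of the proof uses only two formal properties of Brauer pairs: they restrict uniquely to subgroups, and $C_G(A)$ fixes $(A,e)$. We call a $G$-poset with these properties a \emph{presheaf} over $\A_p(G)$, see Definition \ref{def:presheaf}. Every $G$-invariant subposet of $\A_p(G)$ that is closed under passing to non-trivial subgroups is an example.

\begin{introtheorem}\label{B}
Let $p$ be odd and $O_p(G)=1$, and assume that $G$ has no component of type $\PSL_n(p^f)$. Then the conclusions of Theorem \ref{A} hold for every presheaf over $\A_p(G)$.
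\end{introtheorem}

The proofs in \cite{AS,PS} rest on the Quillen dimension property, that is, on cycles supported on elementary abelian subgroups of the largest rank. Such subgroups need not lie in a defect group of $b$, so we need cycles through every elementary abelian subgroup. Their existence also locates homology in specific degrees.

\begin{introtheorem}\label{C}
Let $p$ be odd and $O_p(G)=1$. Assume that every component of $G$ of order divisible by $p$ is of Lie type in an odd characteristic different from $p$. If a presheaf $X$ over $\A_p(G)$ has a maximal element of rank $r$, then $\HH_{r-1}(X;\QQ)\neq0$. In particular, $\HH_{r-1}(\A_p(b);\QQ)\neq0$ if the defect groups of $b$ have $p$-rank $r$.
\end{introtheorem}

These three theorems use the Classification of the Finite Simple Groups and Alperin's theorem. They use none of the main theorems of \cite{AS,PS,DR,OAI}, so they also give a new proof of the original conjecture for odd primes. For $p=2$ our result is partial, and it depends on \cite{OAI}.

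\begin{introtheorem}\label{D}
Let $p$ be any prime and $b$ a $p$-block of $G$ of maximal defect. Then $\HH_*(\A_p(G);\FF_p)$ embeds in $\HH_*(\A_p(b);\FF_p)$. Hence, by \cite{OAI}, if $p=2$ and $O_2(G)=1$, then $\A_2(b)$ is not contractible.
\end{introtheorem}

We leave open the $2$-blocks of non-maximal defect. Note also that Quillen's easy implication does not extend to blocks: for a non-principal $3$-block of the dihedral group of order $42$, the poset $\A_3(b)$ consists of two points.

\textbf{Preview of the proof.} We keep the division of components made by Aschbacher and Smith. Components of Lie type in odd characteristic different from $p$ are removed, together with $O_{p'}(G)$, by a version of the homology propagation of \cite{AS,PS}. As in \cite{Diaz,DM,DR}, our cycles are combinations of conjugates of subdivided simplices. We obtain them by counting dimensions, and we must allow coefficients in arbitrary representations of the automizer. In linear and unitary groups of large rank, the count is a recursion of the kind familiar from the Golod--Shafarevich inequality and the Lov\'asz local lemma. The remaining components are treated by fixed points, following ideas of Oliver \cite{Oliver}, Robinson \cite{Robinson} and \cite{AK,AS}. We know only the statement of \cite{OAI}, and make no comparison with its methods.

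\textbf{Outline of the paper.} Sections \ref{sec:group} and \ref{sec:top} contain the preliminaries. Theorem \ref{C} is proved in Section \ref{sec:C}, Theorems \ref{A} and \ref{B} in Section \ref{sec:AB}, and Theorem \ref{D} in Section \ref{sec:D}. The prime $p$ is odd except in Section \ref{sec:D}.

\section{Group theoretical preliminaries}\label{sec:group}

\subsection{Brauer pairs}
Let $k$ be an algebraically closed field of characteristic $p$. Blocks are primitive central idempotents. For a $p$-subgroup $A$, the Brauer homomorphism $\Br_A\colon(kG)^A\to kC_G(A)$ is truncation to $C_G(A)$. A $b$-Brauer pair is a pair $(A,e)$, where $e$ is a block of $kC_G(A)$ and $\Br_A(b)e=e$. If $A$ is abelian and $A'\le A$, then $(A',e')\le(A,e)$ means that $\Br_A(e')e=e$. Given $(A,e)$ and $A'$, exactly one block $e'$ has this property \cite{AB}.

\subsection{Simple groups}
We use \cite{GLS} for groups of Lie type and their automorphisms, and \cite{Atlas} for individual groups. We need the following facts.

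\begin{itemize}
\item[(F1)] Let $L$ be a simple group that is alternating, sporadic, or of Lie type in characteristic $2$. A Sylow $2$-subgroup of $L$ normalizes no non-trivial $p$-subgroup of $\Aut(L)$, unless $p=3$ and $L$ is $M_{11}$, $Ly$, or $A_n$ with $n\equiv3\pmod4$. See \cite{KM} and \cite[Corollary 3.1.4]{GLS}.
\item[(F2)] Let $\bG$ be an adjoint simple algebraic group in characteristic different from $p$. If $\bG$ has a non-toral elementary abelian $p$-subgroup of rank $r$, then $\bG$ has type $A$ or exceptional type. In the exceptional case, either $p=5$ and $r=3$, or $p=3$ and $r\le5$, with $r\le4$ in type $E_6$. See \cite{Griess} and \cite[Section 8]{AGMV}. Also, in type $D_4$, the centralizer of a graph automorphism of order $3$ is $G_2$ or $\PGL_3$, and has $3$-rank $2$.
\item[(F3)] Let $S$ be a simple group of Lie type in odd characteristic different from $p$. A subgroup of order $p$ of $\Aut(S)$ has at least $10$ conjugates under $S$. Indeed, only $\PSL_2(5)$, $\PSL_2(7)$ and $\PSL_2(9)$ have proper subgroups of index less than $10$, and for them the numbers are $10$, $28$ and $36$.
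\end{itemize}

\subsection{Test subgroups}

\begin{defn}
A \emph{test} for a non-abelian simple group $L$ is a subgroup $K=Q\langle c\rangle$ of $L$, where $Q\ne1$ is a $2$-group and $c\in N_L(Q)$, satisfying one of the following.
\begin{itemize}
\item[(T0)] $K$ normalizes no non-trivial $p$-subgroup of $\Aut(L)$.
\item[(T2)] $K$ normalizes exactly two non-trivial $p$-subgroups $U^+,U^-$ of $\Aut(L)$. They are elementary abelian subgroups of $L$, they are inverted by an element of $Q$, and $C_{\Aut(L)}(U^\pm)=U^\pm$.
\end{itemize}
The test is \emph{central} if $c$ centralizes $Q$.
\end{defn}

\begin{prop}\label{prop:tests}
Let $L$ be a non-abelian simple group that is not of Lie type in an odd characteristic different from $p$. Then $L$ has a test. It can be chosen central unless $p=3$ and $L$ is $A_7$ or $M_{11}$, and of kind {\rm(T0)} unless $L\cong\PSL_n(p^f)$.
\end{prop}

\begin{proof}
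For the groups in (F1) we take a Sylow $2$-subgroup and $c=1$, apart from the exceptions with $p=3$. For those, $\Aut(L)/L$ is a $2$-group, so it suffices to show that an elementary abelian $3$-subgroup $P\le L$ normalized by $K$ is trivial.

For $A_n$ with $n\ge11$, let $c$ be a $7$-cycle and $Q$ a Sylow $2$-subgroup of the alternating group on the other $n-7$ points. For $x\in P$, the $\langle c\rangle$-conjugates of $[x,c]$ together move at most $14$ points, so they generate a group of rank at most $4$. As $3$ has order $6$ modulo $7$, we get $[P,c]=[P,c,c]=1$. Thus $P\le A_{n-7}$, and $P=1$ because $4\mid n-7$. For $Ly$, let $c$ have order $7$, so that $C_L(c)\cong C_7\times\SL_2(3)$, and let $Q=O_2(C_L(c))$. Since $Ly$ has $3$-rank $5$, again $c$ centralizes $P$, and $P=1$. For $A_7$ and $M_{11}$ take $K\cong A_4$, with orbits of sizes $6$ and $1$ in the first case. This subgroup of $A_7$ preserves no $3$-set and no partition into two $3$-sets and a point. The $3$-local subgroups of $M_{11}$ have normal Sylow $3$-subgroups, so they contain no $A_4$.

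Now let $L$ be of Lie type over $\FF_q$, with $q=p^f$. If $K$ lies in no proper parabolic subgroup, then by the Borel--Tits theorem a $p$-subgroup normalized by $K$ meets $L$ trivially, and so centralizes $K$. Hence (T0) follows once we know in addition that no field, graph-field or graph automorphism $\psi$ of order $p$ centralizes $K$. We use repeatedly that
\begin{equation}\label{eq:field}
\begin{gathered}
\text{a field automorphism of order $p$ of $\PSL_2(q')$}\\
\text{centralizes no element of order $(q'+1)/2$.}
\end{gathered}
\end{equation}

\emph{$L$ is neither $\PSL_n(q)$ nor a Ree group.} In the simply connected group $\bG$, let $u$ be the central involution of a long root subgroup $J\cong\SL_2(q)$. The connected group $\bC=C_\bG(u)$ is semisimple, except in the unitary case, where its centre is anisotropic. In each factor $Y$ of Lie type of $\bC^F$, choose a semisimple element $c_Y$ lying in no proper parabolic subgroup of $Y$. Take $c_Y$ of order $q'+1$ if $Y\cong\SL_2(q')$, and otherwise of order a Zsigmondy prime for the (twisted) Coxeter number. Let $c$ and $Q$ be the images in $L$ of $\prod c_Y$ and $\langle u\rangle$.

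Suppose that $K$ lies in a proper rational parabolic subgroup. This parabolic is defined by a rational cocharacter centralized by $u$, and that cocharacter is not central in $\bC$. So $c$ lies in a proper rational parabolic subgroup of $\bC$, a contradiction.

An automorphism $\psi$ centralizing $K$ permutes the factors $Y$. Unless $p=3$ and $\bG$ has type $D_4$, it normalizes $J$ and induces a field automorphism on it, against \eqref{eq:field}. In the remaining case the same contradiction arises on some factor $\SL_2(q')$, unless $L$ is untwisted and $\psi$ is a graph automorphism. Then $\psi$ permutes cyclically three of the four factors $\SL_2(q)$, and we prevent this by modifying $K$. If $q\equiv3\pmod 4$, add to $Q$ the Sylow $2$-subgroups of the groups $\langle c_Y\rangle$. If $q\equiv1\pmod4$, choose the four $c_Y$ with the same eigenvalues and replace two of them by their squares.

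\emph{$L={}^2G_2(q)$, $q\ge27$.} Take an involution $u$, put $Q=\langle u\rangle$, and take $c$ of order $(q+1)/2$ in the factor $\PSL_2(q)$ of $C_L(u)$. Then $K$ contains a four-group, so it lies in no Borel subgroup, and \eqref{eq:field} applies.

\emph{$L=\PSL_2(q)$, $q\equiv3\pmod4$.} Take $K$ cyclic of order $(q+1)/2$, which is even, and use \eqref{eq:field}.

\emph{$L=\PSL_{2m}(q)$, $m\ge2$.} Write the natural module as $\FF_q^2\otimes\FF_q^m$. Let $Q$ be the image of $Q_8\otimes1$ and $c$ the image of $1\otimes c_0$, where $c_0\in\SL_m(q)$ has order $(q^m-1)/(q-1)$. Then $K$ is irreducible. A field automorphism centralizing $Q$ induces one on the factor $\PGL_m(q)$. There it centralizes only semisimple elements of order at most $2q^{(m-1)/3}$, while $c$ has order at least $q^{m-1}/m$, which is larger since $q\ge27$.

\emph{$L=\PSL_n(q)$ with $n$ odd, or with $n=2$ and $q\equiv1\pmod4$.} Let $K$ be the image of $\{\operatorname{diag}(g,\det g^{-1})\}$, where $g$ runs over a Singer subgroup $\FF_{q^{n-1}}^\times$ of $\GL_{n-1}(q)$. This cyclic group stabilizes exactly two proper non-zero subspaces. Let $U^\pm$ be the unipotent radicals of their stabilizers. They are self-centralizing in $\Aut(L)$, and $K$ acts on each as the subgroup of index $\gcd(n,q-1)$ of $\FF_{q^{n-1}}^\times$. This subgroup contains $-1$ and is irreducible over $\FF_p$. Let $Q$ be the subgroup of order $2$ of $K$. A $p$-subgroup $P$ normalized by $K$ satisfies $P=(P\cap L)C_P(K)$, and $P\cap L$ is $1$, $U^+$ or $U^-$. The group $C_P(K)$ normalizes $U^+$ and centralizes it by Schur's lemma. So $C_P(K)\le C_{U^+}(K)=1$, and (T2) holds.
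\end{proof}

\section{Topological preliminaries}\label{sec:top}

Homology has rational coefficients unless stated otherwise.

\begin{defn}\label{def:presheaf}
A \emph{presheaf} over $\A_p(G)$ is a finite $G$-poset $X$ with an equivariant order-preserving map $X\to\A_p(G)$, $x\mapsto E_x$, such that, for all $x\in X$, the map $X_{\le x}\to\A_p(E_x)$ is an isomorphism and $C_G(E_x)$ fixes $x$.
\end{defn}

The rank of $x$ is that of $E_x$. We write $x|_A$ for the element below $x$ that lies over $A$. For $C\le G$, we put $X_C=\{x\in X\mid E_x\le C\}$.

\subsection{Steinberg modules}
Let $E$ be elementary abelian of rank $r$. Let $\St(E)$ be the top reduced homology group of the poset of proper non-trivial subgroups of $E$, with $\St(E)=\QQ$ for $r\le1$. It has dimension $p^{\binom r2}$. For $D\le E$, keeping only the chains through $D$ gives a map $\partial_D\colon\St(E)\to\St(D)\otimes\St(E/D)$. We identify hyperplanes of $E$ with points $\lambda$ of the projective space of the dual $E^*$. The following facts are standard \cite{Bjorner,Reeder}.

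\begin{itemize}
\item[(S1)] $\St(E)$ is spanned by the apartment classes $[\lambda_1,\dots,\lambda_r]$, with the $\lambda_i$ independent. These are the boundaries of the subdivided simplices of \cite{DR}. The map $\partial_\lambda$ kills such a class unless $\lambda$ is one of the $\lambda_i$. In that case it deletes $\lambda$ and restricts the other entries, up to sign.
\item[(S2)] If $E=A\times B$, concatenation of apartments embeds $\St(A)\otimes\St(B)$ in $\St(E)$, with image $\St(A)*\St(B)$. For fixed $B$, we have $\St(E)=\bigoplus_A\St(A)*\St(B)$, where $A$ runs over the complements of $B$.
\item[(S3)] For a spanning set of points $\Lambda$, let $U(\Lambda)$ be the span of the apartments with entries in $\Lambda$. For $\lambda\in\Lambda$, we have $U(\Lambda)=\bigoplus_W\lambda*U(\Lambda\cap W)$, where $W$ runs over the hyperplanes of $E^*$ that are spanned by points of $\Lambda$ and miss $\lambda$.
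\item[(S4)] If $0\ne\sigma\in\St(E)$ and $B\le E$, then $\partial_D\sigma\ne0$ for some complement $D$ of $B$. This is because the support of $\sigma$ contains a chamber opposite to any given one.
\end{itemize}

\subsection{Flexible pairs}
Let $E$ be an elementary abelian $p$-subgroup of a finite group, and let $M$ be a subgroup normalized by $E$. Put $\overline E=E/C_E(M)$.

\begin{defn}
Let $V$ be a finite-dimensional rational representation of $N_M(E)/C_M(E)$. A \emph{$V$-cycle} on $M$ is a function $z\colon M\to\St(\overline E)\otimes V$ such that, for all $m\in M$,
\begin{align}
z(mn)&=n^{-1}z(m)&&\text{for all }n\in N_M(E),\tag{Z1}\\
\sum_{g\in C_M(H)}\partial_Hz(mg)&=0&&\text{for all hyperplanes $H$ of $\overline E$.}\tag{Z2}
\end{align}
The pair $(M,E)$ is \emph{flexible} if there is a non-zero $V$-cycle for every $V\ne0$.
\end{defn}

Let $\Cos(M,E)$ be the poset of pairs $(A,mC_M(A))$ with $1\ne A\le\overline E$. Condition (Z2) says that $z$ is a top-dimensional cycle of this poset with coefficients in $V$. Left translates of $V$-cycles are $V$-cycles, so a non-zero one may be assumed to satisfy $z(1)\ne0$.

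For a non-zero $N_M(E)$-invariant subspace $U$ of $\St(\overline E)$, the functions $M\to U\otimes V$ satisfying (Z1) form a space of dimension $|M:N_M(E)|\dim U\dim V$. Divide the dimension of the subspace of $V$-cycles by this number, and let $\delta(M,E,U)$ be the infimum of the quotient over $V\neq0$.

\begin{lem}\label{lem:formal}
Let $E$ normalize all the subgroups below.
\begin{itemize}
\item[(a)] If $M\le N$, $C_E(M)=C_E(N)$ and $(M,E)$ is flexible, then so is $(N,E)$.
\item[(b)] If $[M_1,M_2]=1$ and both $(M_i,E)$ are flexible, then so is $(M_1M_2,E)$.
\item[(c)] If $M$ is a $p'$-group, then $(M,E)$ is flexible.
\item[(d)] If $M$ is perfect, $Z(M)$ is a $p'$-group and $(M/Z(M),E)$ is flexible, then so is $(M,E)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Extend a $V$-cycle $z$ by zero. It still satisfies (Z2), and so does each function $m\mapsto nz(mn)$ with $n\in N_N(E)$. The sum of these functions satisfies (Z1), and its value at $1$ is $|N_M(E)|z(1)$.

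(b) Put $K_i=C_E(M_i)$ and $K=K_1\cap K_2$. Given $V$, take a $V$-cycle $z_2$ on $M_2$ with $z_2(1)\ne0$. By (S4), there is a complement $D/K_2$ of $K_1K_2/K_2$ in $E/K_2$ with $\partial_{D/K_2}z_2(1)\ne0$. Then $E/K=D/K\times K_1/K$. Put $M_2'=C_{M_2}(D)$. Let $V'$ be the space of functions $M_2'\to\St(E/D)\otimes V$ that satisfy (Z1), and satisfy (Z2) for the hyperplanes containing $D$. It is non-zero: restrict $\partial_{D/K_2}z_2$ to $M_2'$ and apply a suitable linear functional on $\St(D/K_2)$.

The group $N_{M_1}(E)$ centralizes $K_1$, and it normalizes $D$ because $M_1\cap E\le K_2$. It acts on $V'$ through $V$. Take a non-zero $V'$-cycle $z_1$ on $M_1$, and define
\[
z(m_1m_2)=z_1(m_1)(m_2)\in\St(E/K_1)\otimes\St(E/D)\otimes V\subseteq\St(E/K)\otimes V
\]
for $m_1\in M_1$ and $m_2\in M_2'$. This is well defined, since $M_1\cap M_2'$ centralizes $E$. If $m_1m_2$ normalizes $E$, then so do $m_1$ and $m_2$, because $m_2$ centralizes $D$ and $m_1$ centralizes $K_1$. Hence $z$ satisfies (Z1). By (S1), $\partial_Hz=0$ unless $H$ contains $K_1$ or $D$, and in those cases (Z2) follows from the same condition in $M_1$ or $M_2'$. Finally, extend $z$ to $M_1M_2$ as in (a).

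(c) Here $N_M(E)=C_M(E)$, and $\Cos(M,E)\cong\A_p(M\rtimes\overline E)$ by the Schur--Zassenhaus theorem. Alperin's theorem \cite[Theorem 8.2.12]{Smith} says that the Quillen poset of a $p$-solvable group with trivial $O_p$ has non-zero homology in its top dimension.

(d) By coprime action, centralizers and normalizers in $M$ of subgroups of $E$ map onto those in $M/Z(M)$. So cycles pull back.
\end{proof}

For a hyperplane $H$ of $\overline E$, put $t_H=|C_M(H):C_M(H)\cap N_M(E)|$. This is the number of conjugates of $E$ under $C_M(H)$.

\begin{lem}\label{lem:count}
We have $\displaystyle\delta(M,E,U)\ge1-\sum_H\frac{\dim\partial_HU}{t_H\dim U}$.
\end{lem}

\begin{proof}
Condition (Z2) is one equation in $\partial_HU\otimes V$ for each pair $(H,mC_M(H))$. Given (Z1), pairs in the same $N_M(E)$-orbit give equivalent equations. The stabilizer of such a pair is $C_M(H)\cap N_M(E)$. So there are at most $\sum_H|M:N_M(E)|\,t_H^{-1}\dim\partial_HU\dim V$ independent linear conditions.
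\end{proof}

The next lemma deals at once with field automorphisms and with permutations of components.

\begin{lem}\label{lem:extend}
Let $B\le\overline E$ have rank $r$, and assume that $N_M(E)$ normalizes $B$ and centralizes $\overline E/B$. Let $U\ne0$ be an $N_M(E)$-invariant subspace of $\St(B)$, and let $t\ge1$ be a lower bound for $t_H$ over the hyperplanes $H\supseteq B$. Suppose that, for every complement $A$ of $B$, the group $B$ acts faithfully on $M_A=C_M(A)$ and
\[
\delta(M_A,E,U)>\frac{p^{1-r}}{(p-1)t}.
\]
Then $(M,E)$ is flexible.
\end{lem}

\begin{proof}
Let $a$ be the rank of $\overline E/B$, let $\delta$ be the least of the numbers $\delta(M_A,E,U)$, and put $\widetilde U=\bigoplus_A\St(A)*U$. A function $M\to\widetilde U\otimes V$ is a family of functions $mM_A\to\St(A)\otimes U\otimes V$, indexed by the pairs $(A,mM_A)$. The group $N_M(E)$ permutes these pairs, with stabilizers $N_{M_A}(E)$. For $H\not\supseteq B$, condition (Z2) holds as soon as each member of the family is a cycle on $M_A$ with coefficients in $\St(A)\otimes V$. Hence these conditions leave at least a proportion $\delta$ of the dimension of the space defined by (Z1).

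There are $(p^a-1)/(p-1)$ hyperplanes $H\supseteq B$. For each of them, $\partial_H\widetilde U$ lies in $\bigoplus_{A'}\St(A')*U$, where $A'$ runs over the complements of $B$ in $H$. Thus
\[
\frac{\dim\partial_H\widetilde U}{\dim\widetilde U}\le\frac{p^{(a-1)r+\binom{a-1}2}}{p^{ar+\binom a2}}=p^{1-a-r}.
\]
As in Lemma \ref{lem:count}, these hyperplanes remove a proportion at most $p^{1-r}/((p-1)t)$.
\end{proof}

\subsection{Propagation}

\begin{prop}\label{prop:propagation}
Let $N\trianglelefteq G$ and $C=C_G(N)$, and assume that $(N,E)$ is flexible for every $E\in\A_p(G)$. Let $X$ be a presheaf over $\A_p(G)$ and let $Q\le C$. If the fixed poset $X^Q$ is $\QQ$-acyclic, then so is $(X_C)^Q$.
\end{prop}

\begin{proof}
Put $Y=X^Q$, on which $N$ acts. Let $\hat0$ be a formal least element, lying over the trivial subgroup. Call $x\in Y\cup\{\hat0\}$ \emph{faithful} if $E_x\cap C=1$. In that case $[E_x,Q]\le E_x\cap C=1$, so all the restrictions of $x$ lie in $Y$. For faithful $x$, put
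\[
Y(x)=\{y\in Y\mid y>x\text{ and }E_y=E_x\times F\text{ with }1\ne F\le C\}.
\]
The map $y\mapsto y|_{E_x(E_y\cap C)}$ is a deformation retraction of the poset of non-faithful elements above $x$ onto $Y(x)$. Let $Y_r$ consist of the non-faithful elements and the faithful elements of rank at most $r$. Then $Y_0\simeq Y(\hat0)=(X_C)^Q$, and for $r\ge1$,
\begin{equation}\label{eq:layer}
H_{r+j}(Y_r,Y_{r-1})=\bigoplus_{x\text{ faithful of rank }r}\St(E_x)\otimes\HH_j(Y(x)).
\end{equation}

Suppose that $(X_C)^Q$ is not acyclic. Choose a faithful $x$ of the largest possible rank $r$ such that $V=\HH_j(Y(x))\ne0$ for some $j\ge-1$. By \eqref{eq:layer}, $Y_r\to Y$ is a homology isomorphism. So it suffices to show that $Y_r$ is not acyclic, and we may assume that $r\ge1$.

Put $E=E_x$. The stabilizer $N_x\le N_N(E)$ acts on $V$, and $C_N(E)$ acts trivially. Take a non-zero cycle with coefficients in the module induced from $V$ to $N_N(E)$, translate it suitably, and project it to $V$. We obtain $z\colon N\to\St(E)\otimes V$ with $z(1)\ne0$, satisfying (Z2), and satisfying (Z1) for $n\in N_x$. It defines a homology class of the join of $\Cos(N,E)$ and $Y(x)$.

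Realize this join as the product of $\Cos(N,E)\cup\{(1,N)\}$ and $Y(x)\cup\{x\}$ with the least element removed. It maps to $Y_r$ by
\[
\big((A,mC_N(A)),\,y\big)\longmapsto m\cdot\big(y|_{A(E_y\cap C)}\big).
\]
This is well defined, because $C_N(A)$ centralizes $A(E_y\cap C)$. In \eqref{eq:layer}, the component at $x$ of the image of our class is
\[
\sum_{n\in N_x/C_N(E)}nz(n)=|N_x:C_N(E)|\,z(1)\ne0.\qedhere
\]
\end{proof}

\section{Proof of Theorem C}\label{sec:C}

\begin{thm}\label{thm:flexible}
Let $N$ be a central product of quasisimple groups with $p'$-centres, each of Lie type in an odd characteristic different from $p$. Then $(N,E)$ is flexible for every elementary abelian $p$-group $E$ normalizing $N$.
\end{thm}

\subsection{Reduction to pieces}
By Lemma \ref{lem:formal}(b,d), we may assume that $N$ is a direct product of simple groups permuted transitively by $E$. Let $L=O^{s'}(\bG^F)$ be one of them, with $\bG$ adjoint in characteristic $s$. Let $E_1$ be the image in $\Aut(L)$ of the stabilizer of $L$ in $E$. Let $B_0\le E_1$ consist of the elements induced by algebraic automorphisms of $\bG$. Then $B_0\le\bG^F$, unless $p=3$ and $\bG$ has type $D_4$. Either $E_1=B_0$, and we put $F_0=F$, or $E_1=B_0\times\langle F_0\rangle$ for a Steinberg endomorphism $F_0$ with $F_0^p=F$ \cite[Section 2.5]{GLS}. In both cases $B_0$ commutes with $F_0$. Let $q$ be the field size attached to $F_0$.

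A \emph{piece} is a non-trivial connected semisimple subgroup $\bM\le\bG$ that is stable under $B_0$ and $F_0$. Given a piece, let $M$ be the product of the $E$-conjugates of $\bM^F\cap L$. Let $B$ be the group of automorphisms of $\bM$ induced by $B_0$, and let $r$ be its rank. We regard $B$ as a subgroup of $\overline E=E/C_E(M)$. Since $[N_M(E),E]\le E\cap M$, the group $N_M(E)$ normalizes $B$ and centralizes $\overline E/B$. For a complement $A$ of $B$, projection to $L$ identifies $M_A$ with $\bM^{F'}\cap L$, where $F'=gF_0$ for some $g\in B_0$. In particular, $B$ acts faithfully on $M_A$.

If $B_0=1$, take $\bM=\bG$. Then $t_H\ge2$ for all $H$, and Lemma \ref{lem:extend} applies with $r=0$, $\delta=1$ and $t=2$. If $L$ is a Ree group and $B_0\ne1$, take again $\bM=\bG$. Then $r=1$, and $B$ has more than $p$ conjugates under $M_A$, so Lemmas \ref{lem:count} and \ref{lem:extend} apply. We exclude these two cases from now on. The sign $\varepsilon$ is $+1$ for linear groups and $-1$ for unitary groups.

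\begin{lem}\label{lem:pieces}
There are pairwise commuting pieces, with $B_0$ acting faithfully on their product, each of which has $r\ge1$ and is of one of the following kinds.
\begin{itemize}
\item[(I)] $B$ is toral and $r\le8$.
\item[(II)] $B$ is not toral, and either $\bM=\bG$ is exceptional or of type $D_4$, or $\bM$ has type $A^\varepsilon_{p-1}$ with $p\mid q-\varepsilon$ and $r=2$.
\item[(III)] $\bM$ has type $A_r^\varepsilon$ with $p\mid q-\varepsilon$ and $r\ge9$, and $B$ is the group of all diagonal elements of order dividing $p$ in $\PGL^\varepsilon_{r+1}(q)$.
\end{itemize}
\end{lem}

\begin{proof}
If $\bG$ is exceptional or of type $D_4$, take $\bM=\bG$. Otherwise, let $\V$ be the natural module of $\bG^{F_0}$. We discard any piece on which $B_0$ acts trivially.

Suppose that $\bG$ is not of type $A$, or that $p\nmid q-\varepsilon$. Then $B_0$ lifts to an elementary abelian group of isometries of $\V$ (of linear maps, in the linear case). Write $\V$ as an orthogonal (respectively, direct) sum of minimal non-degenerate (respectively, irreducible) submodules. The group $B_0$ acts on each through a cyclic quotient. If there are at most five summands, take $\bM=\bG$. Otherwise, group them in sets of three to five, and take the special isometry group of the sum of each set. These pieces are of kind (I). The action on their product is faithful, because no scalar isometry has order $p$.

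Now let $\bG$ have type $A^\varepsilon$ with $p\mid q-\varepsilon$. Suppose that two elements of $B_0$ have non-commuting lifts to $\GL^\varepsilon(\V)$. These lifts generate a matrix algebra of degree $p$, which is stable under adjoints in the unitary case. So $\V=\V_1\otimes\V_2$ with $\dim\V_1=p$, and $B_0=B_1\times B_2$, with $B_1$ of rank $2$ and $B_i$ acting on $\V_i$ only. Then $\SL(\V_1)$ is a piece of kind (II), and we continue with $\V_2$.

We may therefore assume that the lifts commute. Taking $p$-th powers of lifts gives a homomorphism $B_0\to Z/Z^p$, where $Z$ is the cyclic group of scalars. Its kernel $B'$, of rank $r'$ say, lifts to a diagonalizable group of exponent $p$, whose eigenspaces are orthogonal in the unitary case. Choose $r'+1$ eigenspaces with affinely independent characters. If $B'=B_0$, choose a non-degenerate line in each, and take the special linear group of the sum of these lines. Otherwise, a lift of $x\in B_0\setminus B'$ has an irreducible minimal polynomial of degree $p$, and we choose a non-degenerate irreducible submodule for it in each of the eigenspaces. These submodules are isometric. So their sum has the form $\V_1\otimes\V_2$, with $x$ acting on $\V_1$ and $B'$ acting diagonally on $\V_2$. Take $\SL(\V_1)$ and $\SL(\V_2)$. All the pieces in this paragraph are of kind (I) or (III).
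\end{proof}

Fix one of these pieces and a complement $A$. Let $\Lambda$ be the set of kernels of the non-trivial weights of $B$ on the Lie algebra of $\bM$. It spans $B^*$, since $B$ acts faithfully on this Lie algebra. If $B$ contains a graph automorphism of $D_4$ and $r\ge2$, we delete $B\cap\bG$ from $\Lambda$. What remains still spans. Indeed, if $e\ne1$ lay in all the remaining hyperplanes, then $B\cap\bG$ would centralize $[\mathfrak g,e]$, which generates the simple Lie algebra $\mathfrak g$ of $\bG$.

The space $U=U(\Lambda)$ is $N_M(E)$-invariant. By Lemmas \ref{lem:formal}(a,b) and \ref{lem:extend}, Theorem \ref{thm:flexible} will follow from the inequality
\begin{equation}\label{eq:goal}
\delta(M_A,E,U)>\frac{p^{1-r}}{p-1}.
\end{equation}

\subsection{Pieces of bounded rank}
In this subsection, $t_H$ refers to the pair $(M_A,E)$. For $H\in\Lambda$, put $\bC=C_\bM(H)^\circ$ and choose $x\in B\setminus H$, with $x$ not a graph automorphism if $r\ge2$. Then $x$ acts non-trivially on the reductive group $\bC$. We call $H$ \emph{central} if $x$ acts trivially on $[\bC,\bC]$. In that case $\bS=[Z(\bC)^\circ,x]$ is a torus of dimension $d(p-1)$ for some $d\ge1$, and $C_\bS(x)$ is elementary abelian of order $p^d$.

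\begin{lem}\label{lem:thick}
If $H$ is not central, then $t_H\ge10$. If $H$ is central, then the piece is of kind {\rm(II)} and $t_H\ge p+1$.
\end{lem}

\begin{proof}
Suppose that $H$ is not central. Then $x$ acts non-trivially on the central quotient of $O^{s'}([\bC,\bC]^{F'})$. This quotient is a product of simple groups of Lie type and, if $s=3$, of copies of $A_4$. If $x$ moves a factor $S$, then $t_H\ge|S|^{p-1}$. Otherwise $x$ acts non-trivially on a factor, which is not $A_4$ because $p\ne s$, and (F3) applies.

Suppose that $H$ is central. If $B$ were toral, it would act on $\bC$ by inner automorphisms and would centralize $Z(\bC)$. So the piece is of kind (II). By (F2), either $p\in\{3,5\}$ or $p\mid q-\varepsilon$, so the order of $q$ modulo $p$ is a power of $2$. Now $|\bS^{F'}|$ is a product of cyclotomic values $\Phi_k(q)$. Such a value is even if $k$ is a power of $2$, and otherwise it has a Zsigmondy prime divisor, which is not $p$. Hence $P=O_{p'}(\bS^{F'})\ne1$. As $x$ acts on $P$ without non-trivial fixed points, $|P|\ge p+1$ and $P=[P,x]\le L$. If $y\in P$ normalizes $E$, then $[y,x]$ is a $p$-element of $P$, so $y=1$. Thus $t_H\ge|P|$.
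\end{proof}

\begin{lem}
Inequality \eqref{eq:goal} holds for pieces of kinds {\rm(I)} and {\rm(II)}.
\end{lem}

\begin{proof}
For a subspace $W$ of $B^*$ spanned by points of $\Lambda$, put $U_W=U(\Lambda\cap W)$ and
\[
\ell(W)=\sum_{\mu\in\Lambda\cap W}\frac{\dim\partial_\mu U_W}{t_\mu\dim U_W}.
\]
By Lemma \ref{lem:count}, we must show that $\ell(B^*)<1-p^{1-r}/(p-1)$. By (S1) and (S3), for every $\lambda\in\Lambda\cap W$,
\begin{equation}\label{eq:recursion}
\ell(W)\le\frac{\dim\partial_\lambda U_W}{t_\lambda\dim U_W}+\max_{W'}\ell(W'),
\end{equation}
where $W'$ runs over the hyperplanes of $W$ that are spanned by points of $\Lambda$ and miss $\lambda$. In particular, $\ell(W)\le\dim W/\min t_\mu$. Lemma \ref{lem:thick} gives $\ell(B^*)\le r/10$ in kind (I), and $\ell(B^*)\le r/4$ in kind (II). This suffices in kind (I), and in kind (II) when $r\le3$.

By (F2), it remains to treat $p=3$ and $r\in\{4,5\}$, with $\bM=\bG$ exceptional. Here $q\ge5$, and it is enough to prove that $\ell(B^*)\le14/15$. Call $\lambda\in\Lambda$ \emph{thin} if it is central and $B\cap\bS\ne1$. If $\lambda$ is central but not thin, then $B\times C_\bS(x)$ is non-toral of rank greater than $r$. So $r=4$ and $\bG$ is not of type $E_6$. Then $\bS^{F'}\le L$, and $t_\lambda\ge|\bS^{F'}|/3^d\ge(16/3)^d>5$. Hence, if there are no thin points, $\ell(B^*)\le5/6$.

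Let $\lambda$ be thin, and take $1\ne u_\lambda\in B\cap\bS$. Since $u_\lambda=[y,x]$ for some $y\in\bS$, the set $\Lambda$ is invariant under the transvection $\tau_\lambda\colon\mu\mapsto\mu+\mu(u_\lambda)\lambda$. Suppose that $\lambda\in W$ and that $\tau_\lambda$ is non-trivial on $W$. Then $\tau_\lambda$ permutes the hyperplanes $W'$ of \eqref{eq:recursion} in orbits of size $3$. The three summands in (S3) belonging to one orbit have the same image under $\partial_\lambda$. So the first term in \eqref{eq:recursion} is at most $1/12$.

Apply this to $W=B^*$. For $r=4$ we get $\ell(B^*)\le1/12+3/4$. Let $r=5$, so that every point that is not thin has $t_\mu\ge10$. Suppose that each $W'$ contains either a point that is not thin, or a thin point $\mu$ with $\tau_\mu$ non-trivial on $W'$. Then
\[
\ell(B^*)\le\tfrac1{12}+\tfrac1{10}+\tfrac34=\tfrac{14}{15}.
\]
Otherwise, some $W'$ is spanned by thin points $\mu$ with $\tau_\mu$ trivial on $W'$. These transvections generate all translations of $\lambda+W'$, so $\Lambda$ contains this affine $4$-space. By (S3) and induction, the apartments in an affine $m$-space over $\FF_3$ span a space of dimension $\prod_{i=1}^m(3^i-1)$. So $\dim U\ge33280$. As $B$ has $121$ hyperplanes, each with a Steinberg module of dimension $3^6$,
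\[
\ell(B^*)\le\frac{121\cdot3^6}{4\cdot33280}<\frac23.\qedhere
\]
\end{proof}

\subsection{Linear and unitary pieces of large rank}

\begin{lem}
Inequality \eqref{eq:goal} holds for pieces of kind {\rm(III)}.
\end{lem}

\begin{proof}
Put $n=r+1\ge10$. By Lang's theorem in the diagonal torus, we may assume that $F'$ acts on $\bM$ as $F_0$ does. Let $R=\FF_{q^2}$ if $\varepsilon=-1$, and $R=\FF_q\times\FF_q$ if $\varepsilon=1$, each with its natural involution. Then $\GL_n^\varepsilon(q)$ is the isometry group of the standard Hermitian module $R^n$. Note that $q\ge5$, and that $q\ge7$ if $\varepsilon=1$.

A \emph{frame} is an ordered decomposition of $R^n$ into orthogonal non-degenerate lines. The set $\mathcal F$ of frames is $M_A/C_{M_A}(E)$. The set $\Lambda$ consists of the points $\lambda_{ij}$, $i<j$, given by the quotients of two diagonal entries. The cosets of the centralizer of $\ker\lambda_{ij}$ are the classes of frames that agree outside the positions $i$ and $j$. The space $U$ has dimension $(n-1)!$ \cite{Bjorner}. Put $\sigma=[\lambda_{12},\lambda_{23},\dots,\lambda_{n-1,n}]$. The images of $\sigma$ under the permutations fixing $1$ are linearly independent, as one sees by applying the maps $\partial_{\lambda_{1j}}$ and using induction.

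The group $N_{M_A}(E)/C_{M_A}(E)$ is a subgroup of $S_n$, and $S_n$ preserves condition (Z2). After inducing $V$ to $S_n$, we may assume that this subgroup is $S_n$. The space defined by (Z1) then has dimension $|\mathcal F|\dim V/n$.

\emph{Marked frames.} Choose a partition $\FF_q^\times=I_1\sqcup I_2$ with $(q-1)/10\le|I_1|\le(q-1)/4$. Given $v\in R^n$ and a frame, let $v_1,\dots,v_n$ be the components of $v$ in the lines of the frame. Call the frame \emph{marked} if $v_1$ has norm in $I_1$ and $v_2,\dots,v_n$ have norms in $I_2$. Among the $q^2$ vectors of a line, exactly $q-\varepsilon$ have any given non-zero norm, and $(q-1)(q-\varepsilon)/q^2\ge36/49$. Averaging over $v$, we find a vector $v$ for which the proportion of marked frames is at least $0.07\cdot0.55^{n-1}$. Fix this $v$.

\emph{Functions with zero sums.} The stabilizer $\Gamma$ of $v$ in $\GL_n^\varepsilon(q)$ acts regularly on the set of marked frames with a given sequence of norms, if this set is non-empty. Fix a frame in it. Let $\Gamma_i$ be the stabilizer of $v_i+v_{i+1}$ in the isometry group of the plane spanned by $v_i$ and $v_{i+1}$. The cosets $\gamma\Gamma_i$ correspond to the classes of frames in this set that agree outside the positions $i$ and $i+1$. The order of $\Gamma_i$ is $q-\varepsilon$ or $q$, according as $v_i+v_{i+1}$ has non-zero or zero norm. So $|\Gamma_i|\ge5$.

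Let $Z_j$ be the space of functions $\Gamma\to\QQ$ with zero sum on every coset $\gamma\Gamma_i$ with $i\le j$, and put $d_j=\dim Z_j/|\Gamma|$. Then $d_0=1$ and $d_1\ge4/5$. The group $\Gamma_j$ commutes with $\langle\Gamma_1,\dots,\Gamma_{j-2}\rangle$ and meets it trivially, so $Z_{j-2}$ is a free $\QQ\Gamma_j$-module. Summing over the cosets of $\Gamma_j$ maps $Z_{j-1}$ into the $\Gamma_j$-invariants of $Z_{j-2}$, with kernel $Z_j$. Therefore
\[
d_j\ge d_{j-1}-\tfrac15d_{j-2}.
\]
Since $1-1/(5\cdot0.72)>0.72$, induction gives $d_j\ge0.72\,d_{j-1}$. Adding over the sequences of norms, we obtain a space $\mathcal S$ of functions on $\mathcal F$ with
\[
\dim\mathcal S\ge0.07\cdot0.396^{n-1}|\mathcal F|.
\]
They are supported on marked frames, and each $f\otimes\sigma$ with $f\in\mathcal S$ satisfies (Z2).

\emph{Symmetrization.} Averaging over $S_n$ maps $\mathcal S\otimes\sigma\otimes V$ to the space of $V$-cycles. This map is injective. Indeed, two marked orderings of the same set of lines have the same first line, and the corresponding images of $\sigma$ are linearly independent. Hence, for $n\ge10$,
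\[
\delta(M_A,E,U)\ge0.07\,n\cdot0.396^{n-1}>\tfrac12\,3^{2-n}\ge\frac{p^{1-r}}{p-1}.\qedhere
\]
\end{proof}

This completes the proof of Theorem \ref{thm:flexible}.

\begin{proof}[Proof of Theorem \ref{C}]
Let $N$ be the product of $O_{p'}(G)$ and the components of $G$. It contains $F^*(G)$, so $C_G(N)$ is a $p'$-group. Let $x\in X$ be maximal, of rank $r$, and put $E=E_x$. By Theorem \ref{thm:flexible} and Lemma \ref{lem:formal}(b,c), there is a cycle $z$ on $N$ with trivial coefficients and $z(1)\ne0$. Consider the map $\Cos(N,E)\to X$, $(A,mC_N(A))\mapsto m\cdot(x|_A)$. It sends $z$ to an $(r-1)$-cycle whose part above $x$ is $|N_x:C_N(E)|\,z(1)\ne0$. This cycle involves maximal simplices of $X$, so it is not a boundary.
\end{proof}

\begin{remark}\label{rmk:DR}
Theorem \ref{C} contains the Quillen dimension property for the $p$-extensions of $\PSU_n(q)$ with $q$ odd and $p\mid q+1$, which is the hypothesis needed in \cite{AS,PS}. We have not quoted this case from \cite{DR}, for the following reason. In the version of that paper which we consulted, the chain for $\PGU_n(q)$ is a sum of conjugates of a subdivided simplex by elements $y$ and $xy$, where $y$ is a permutation matrix. Since $y$ normalizes the relevant diagonal subgroup $E$ of $\PGU_n(q)$, the chain is supported on $\A_p(E)\cup\A_p({}^xE)$. For $n\ge3$ we have $E\cap{}^xE\neq1$. So this union is contractible of dimension $n-2$, and it carries no non-zero $(n-2)$-cycle.
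\end{remark}

\section{Proof of Theorems A and B}\label{sec:AB}

Let $O_p(G)=1$, and let $X$ be either $\A_p(b)$ or a presheaf as in Theorem \ref{B}. Let $N$ be the product of $O_{p'}(G)$ and the components of Lie type in odd characteristic different from $p$. By Theorem \ref{thm:flexible} and Lemma \ref{lem:formal}(b,c), the normal subgroup $N$ satisfies the hypothesis of Proposition \ref{prop:propagation}.

Put $C=C_G(N)$. Let $L_1,\dots,L_\nu$ be the components not contained in $N$, and let $M\le C$ be their product. Since $NM\ge F^*(G)$, the group $Z=C_C(M)$ lies in $Z(F(G))\le N$. So $Z$ is a central $p'$-subgroup of $C$, and it acts trivially on $X_C$.

By Proposition \ref{prop:tests}, choose a test $K_i=Q_i\langle c_i\rangle$ for each $\overline L_i=L_i/Z(L_i)$. Choose it central and of kind (T0) whenever that proposition allows. Let $Q$ be the Sylow $2$-subgroup of the preimage of $\prod Q_i$ in $M$. Let $c\in M$ be a preimage of $(c_1,\dots,c_\nu)$, and put $K=Q\langle c\rangle$.

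\begin{lem}\label{lem:odd}
The reduced Euler characteristic of $(X_C)^K$ is odd.
\end{lem}

\begin{proof}
Let $A\in\A_p(C)$ be normalized by $K$. Suppose that $a\in A$ moves some $L_i$, and let $u\in Q$ map to a non-trivial element of $Q_i$. Then $[u,a]\in A$ has even order, which is impossible. So $A$ embeds in $\prod\Aut(\overline L_i)$, and its $i$-th projection is normalized by $K_i$.

This projection is trivial if $K_i$ is of kind (T0). In the situation of Theorem \ref{B}, it follows that $(X_C)^K$ is empty, and we are done. So let $X=\A_p(b)$. If $K_i$ is of kind (T2), the projection is $1$, $U_i^+$ or $U_i^-$, and we identify $U_i^\pm$ with their unique lifts to $p$-subgroups of $L_i$. Taking commutators with an element of $Q_i$ that inverts $U_i^\pm$, we see that $A$ contains its $i$-th projection. Therefore the $K$-invariant members of $\A_p(C)$ are exactly the groups
\[
A=\prod_{i\in J}U_i^{\pm},
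\]
where $J$ is a non-empty set of indices of kind (T2) and the signs are arbitrary.

Put $L_J=\prod_{i\in J}L_i$. An element of $C_G(A)$ normalizes each $L_i$ with $i\in J$, and by (T2) it acts on $\overline L_i$ as an element of $U_i^\pm$. Hence $C_G(A)=A\times C_G(L_J)$. So the blocks of $kC_G(A)$ are those of $kC_G(L_J)$. The central idempotent $\Br_A(b)$ is a sum of such blocks, so it equals the truncation of $b$ to $C_G(L_J)$. The group $K$ acts on $C_G(L_J)$ by inner automorphisms, and fixes all these blocks.

Thus the number $x_J$ of elements of $(X_C)^K$ lying over $A$ depends on $J$, but not on the signs. The elements of $(X_C)^K$ below one of them form the face poset of a simplex with $|J|$ vertices. Consequently,
\[
\widetilde\chi\big((X_C)^K\big)=-1-\sum_{J\ne\emptyset}(-2)^{|J|}x_J,
\]
which is odd.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Suppose that $X$ is $\FF_2$-acyclic. By Smith theory, $X^Q$ is $\FF_2$-acyclic, and hence $\QQ$-acyclic. By Proposition \ref{prop:propagation}, $(X_C)^Q$ is $\QQ$-acyclic. The Lefschetz fixed point formula for $c$ then gives $\widetilde\chi((X_C)^K)=0$, against Lemma \ref{lem:odd}.

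Now suppose that $X$ is $\QQ$-acyclic and that all the tests are central. By Proposition \ref{prop:propagation}, applied with the trivial subgroup, $X_C$ is $\QQ$-acyclic. So $\widetilde\chi((X_C)^c)=0$. Since $[Q,c]\le Z$, the $2$-group $Q$ acts on $(X_C)^c$. Therefore
\[
\widetilde\chi\big((X_C)^K\big)\equiv\widetilde\chi\big((X_C)^c\big)=0\pmod2,
\]
against Lemma \ref{lem:odd} again. By Proposition \ref{prop:tests}, the tests are all central unless $p=3$ and $G$ has a component of type $A_7$ or $M_{11}$.
\end{proof}

\section{Proof of Theorem D}\label{sec:D}

Here $p$ is any prime. A block $b$ of maximal defect has an irreducible character of degree prime to $p$. Let $\tau\colon kG\to k$ be the trace function of a reduction of it modulo $p$, so that $\tau(b)\ne0$. Since $\tau$ is constant on conjugacy classes, $\tau(\Br_A(y))=\tau(y)$ for every $p$-subgroup $A$ and every $y\in(kG)^A$. Hence, for a $b$-Brauer pair $(A',e')$ and an elementary abelian $p$-subgroup $A\ge A'$,
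\begin{equation}\label{eq:measure}
\sum_{(A,e)\ge(A',e')}\tau(e)=\tau(\Br_A(e'))=\tau(e').
\end{equation}
This includes the case $(A',e')=(1,b)$.

Define a map from the augmented chain complex of $\A_p(G)$ over $k$ to that of $\A_p(b)$. In degree $-1$ it is multiplication by $\tau(b)$. In degree $n\ge0$ it is
\[
(A_0<\dots<A_n)\longmapsto\sum_{x=(A_n,e)\in\A_p(b)}\tau(e)\,\big(x|_{A_0}<\dots<x|_{A_n}\big).
\]
It commutes with the face maps that keep $A_n$, and it commutes with the last face map by \eqref{eq:measure}. By \eqref{eq:measure} again, its composite with the projection $\A_p(b)\to\A_p(G)$ is multiplication by $\tau(b)$. So $\HH_*(\A_p(G);k)$ is a direct summand of $\HH_*(\A_p(b);k)$, which gives the first assertion.

If $O_p(G)=1$, then $\A_p(G)$ has non-zero reduced rational homology by \cite{OAI}, and hence non-zero reduced homology modulo $p$. This gives the second assertion. \qed

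\end{document}
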